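\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=a4paper,margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sq}{\mathcal{S}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dens}{dens}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{thma}{Theorem A}

\title{Discrete spherical maximal functions in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the discrete spherical maximal theorem of Magyar, Stein and Wainger fails on $\ell^p(\Z^3)$ for every finite $p$. The failure persists when the squared radii are confined to any set of positive density, and it already occurs along lacunary sequences. The pointwise ergodic theorem and the pinned distance theorem fail as well. The cause is the existence of sets of arbitrarily small density which contain an entire lattice sphere about most points of $\Z^3$.

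In the positive direction, we prove that the maximal function over the odd integer radii up to $N$ has norm $N^{o(1)}$ on $\ell^p(\Z^3)$ precisely when $p\geq 2$, and that a power of $\log N$ must be lost. The main ingredient is a weighted mean value estimate for a Hermitian theta function. For the maximal function over all admissible radii we determine the exponent of growth when $p\leq 5/2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For $\la\in\N$ let $\Sigma_\la=\{y\in\Z^n:|y|^2=\la\}$ and $r(\la)=\#\Sigma_\la$. When $r(\la)>0$, the discrete spherical average of a function $f$ on $\Z^n$ is
\[
A_\la f(x)=\frac1{r(\la)}\sum_{y\in\Sigma_\la}f(x-y).
\]
To a set $\LL$ of such $\la$ we attach the maximal function $A_{\LL,*}f=\sup_{\la\in\LL}|A_\la f|$. Following work of Magyar \cite{Mag97}, Magyar, Stein and Wainger \cite{MSW} proved the basic theorem of the subject.

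\begin{thma}
Let $n\geq5$. Then $A_{\N,*}$ is bounded on $\ell^p(\Z^n)$ exactly when $p>\frac n{n-2}$.
\end{thma}

This inequality underlies Magyar's pointwise ergodic theorem for spheres \cite{Mag02} and the theorem of Lyall and Magyar \cite{LM} on pinned distances in dense subsets of $\Z^n$, both for $n\geq5$.

Sparser sets of radii allow smaller exponents. For lacunary $\LL$ and $n\geq5$, Kesler, Lacey and Mena \cite{KLM} obtained boundedness for $p>\frac{n-2}{n-3}$, and Cook and Hughes \cite{CH} treated Birch--Magyar averages for general forms in many variables. On the other hand, an example of Zienkiewicz, generalized in \cite{CH}, gives lacunary sequences for which boundedness fails when $p<\frac n{n-1}$. See \cite{Hug26} for a recent discussion of general $\LL$.

When $n\leq4$ the numbers $r(4^j)$ are bounded, and this rules out every finite $p$ for the full maximal function. For $n=3$ and $n=4$ one removes this defect by discarding the multiples of $4$. The resulting problem for $n=4$ is discussed in \cite{CH,HNW}, and lacunary results in that dimension appear in \cite{Hug19,AM}.

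This paper is about the case $n=3$, which we assume from now on. The admissible values are
\[
\Gamma=\{\la\in\N:\la\not\equiv0,4,7 \bmod 8\}.
\]
By theorems of Gauss and Siegel (see \cite{Gro}),
\begin{equation}\label{siegel}
\la^{1/2-\eps}\lesssim_\eps r(\la)\lesssim_\eps\la^{1/2+\eps}\qquad(\la\in\Gamma),
\end{equation}
and these spheres become equidistributed \cite{Duke,DSP}. The known examples therefore leave room for a maximal theorem over $\Gamma$ when $p>3$, and over lacunary subsets of $\Gamma$ when $p>3/2$. The circle method does not decide the question. Even with the Kloosterman refinement, the approximation to the multiplier of $A_\la$ has an error $O(\la^{(3-n)/4+\eps})$ (see \cite{Hug19}), which is trivial for $n=3$.

\subsection{The main results}

We show that neither of these maximal theorems holds for any finite $p$. The question then becomes how quickly the norms grow. For $N\geq2$ put
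\[
C_p(\LL,N)=\|A_{\LL\cap[1,N^2],*}\|_{\ell^p(\Z^3)\to\ell^p(\Z^3)}.
\]
Let $\Sq\subset\Gamma$ be the set of odd squares, which corresponds to the admissible integer radii. For this set we find the exponent of growth for every $p$.

\begin{thm}\label{integer}
For $1\leq p<\infty$ and $\eps>0$,
\[
N^{\frac2p-1}+(\log N)^{\frac1{2p}}\ \lesssim_p\ C_p(\Sq,N)\ \lesssim_{p,\eps}\ N^{\eps}\bigl(N^{\frac2p-1}+1\bigr).
\]
\end{thm}

At the critical exponent $p=2$ this replaces the trivial bound $N^{1/2}$ by $N^\eps$. For the whole of $\Gamma$, the argument of \cite{Mag97} gives the correct exponent of growth for $p\leq2$. We extend that range.

\begin{thm}\label{all}
For $1\leq p\leq5/2$ we have $C_p(\Gamma,N)=N^{\frac3p-1+o(1)}$.
\end{thm}

Our negative result holds for every nondegenerate ternary form. Given $\LL\subseteq\N$, let $\LL_q$ be the set of residue classes modulo $q$ which contain infinitely many elements of $\LL$, and put
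\[
\delta(\LL)=\inf_{q\geq1}\frac{\#\LL_q}{q}.
\]

\begin{thm}\label{nikodym}
Let $Q$ be a nondegenerate integral quadratic form in three variables, and let $\delta(\LL)>0$. For every $\eps>0$ there are periodic sets $E,F\subseteq\Z^3$, with $\dens E<\eps$ and $\dens F>1-\eps$, such that every $x\in F$ satisfies
\[
\{y\in\Z^3:Q(x-y)=\la\}\subseteq E\qquad\text{for infinitely many }\la\in\LL.
\]
\end{thm}

Stein's spherical maximal theorem forbids such sets in $\R^3$, and Theorem~A forbids them in $\Z^n$ for $n\geq5$. Since entire level sets lie in $E$, the choice of weights on them is irrelevant. In particular, the next statement covers the Birch--Magyar averages of \cite{CH} for ternary quadratic forms, with any cutoff.

\begin{cor}\label{failure}
Let $Q$ and $\LL$ be as in Theorem~\ref{nikodym}. For each $\la\in\LL$ let $\sigma_\la$ be a finitely supported probability measure on $\{y\in\Z^3:Q(y)=\la\}$.
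\begin{enumerate}
\item The operator $f\mapsto\sup_{\la\in\LL}|\sigma_\la*f|$ is not of restricted weak type $(p,p)$ for any $p<\infty$.
\item Let $T$ be a free measure preserving action of $\Z^3$ on a standard probability space $(\Omega,\mu)$, and let $0<\eps<1$. There is a set $G$ with $\mu(G)<\eps$ such that, for almost every $\omega$, the average $\sum_y\sigma_\la(y)\1_G(T^y\omega)$ equals $1$ for infinitely many $\la\in\LL$. These averages diverge on a set of measure greater than $1-\eps$.
\end{enumerate}
\end{cor}

The pinned distance theorem of \cite{LM} fails too.

\begin{cor}\label{pinned}
For every $\eps>0$ there is a set $G\subseteq\Z^3$ of upper density at least $1-\eps$ with the following property. For every $x\in G$ and every $q\in\N$, there are infinitely many $\la\in\Gamma$ such that no point of $G$ is at distance $q\sqrt\la$ from $x$.
\end{cor}

The hypothesis $\delta(\LL)>0$ is a weak one, as the following examples show.
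\begin{itemize}
\item {\bf Dense sets}: $\delta(\LL)$ is at least the upper density of $\LL$. Thus $A_{\Gamma,*}$ is unbounded for all finite $p$, and it does not help to pass to an arithmetic progression or to the squarefree values.
\item {\bf An explicit lacunary sequence}: the numbers $\la_j=4(j!+j)+1$ lie in $\Gamma$ and satisfy $\la_j\equiv4j+1\bmod q$ for $j\geq q$. Hence $\delta=1/4$.
\item {\bf Random lacunary sequences}: choose $\la_j\in\Gamma\cap[4^j,2\cdot4^j]$ uniformly and independently. By the Borel--Cantelli lemma, $\delta=5/8$ almost surely.
\end{itemize}

We have not determined the growth of $C_p(\Gamma,N)$ for $p>5/2$, and Theorem~\ref{integer} leaves a gap between a logarithm and $N^\eps$. We expect the following.

\begin{conj}
For $p\geq3$ we have $C_p(\Gamma,N)=N^{o(1)}$.
\end{conj}

\begin{conj}
For $p\geq2$ the norm $C_p(\Sq,N)$ is at most a power of $\log N$.
\end{conj}

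\subsection{Notation}

\begin{itemize}
\item $X\lesssim Y$ means $|X|\leq CY$ for a constant $C$, which may depend on $p$ and $\eps$. The value of $\eps$ in a factor $N^\eps$ may change from line to line.
\item $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\sum_xf(x)e(x\cdot\xi)$. The distance from $t$ to $\Z$ is $\|t\|$.
\item $(a,q)$ is the greatest common divisor, $\tau$ is the divisor function, and $\varphi$ is Euler's function. For a prime $\ell$, we write $\ell\parallel a$ if $\ell\mid a$ and $\ell^2\nmid a$.
\item A subset of $\Z^3$ is periodic if it is invariant under $q\Z^3$ for some $q\in\N$, and $\dens$ denotes its density.
\item $U^*$ is the conjugate transpose of a matrix $U$, and $\adj U$ is its adjugate.
\item For $\alpha\in\R$ and $\xi\in\R^3$ we put
\[
H(\alpha,\xi)=\begin{pmatrix}\alpha+\xi_1&\xi_2+i\xi_3\\ \xi_2-i\xi_3&\alpha-\xi_1\end{pmatrix},
\qquad\text{so that}\quad\det H(\alpha,\xi)=\alpha^2-|\xi|^2 .
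\]
\end{itemize}

\section{Reduction to a mean value of a theta function}\label{reduction}

The upper bound in Theorem~\ref{integer} is proved in three steps.
\begin{enumerate}
\item Parametrize the spheres of integer radius by pairs of Gaussian integers. The generating function in the radius is then a theta function in four variables.
\item Dominate the supremum by an integral over the circle, as in \cite{Mag97,MSW}, and apply the Cauchy--Schwarz inequality with a weight.
\item Show that the theta function is large only near rational points of a quadric, and count these points.
\end{enumerate}
In Step~2 the supremum over frequencies $\xi$ stays outside the integral. This matters because the arcs on which our theta function is large move with $\xi$.

Let $r^*(\la)$ be the number of primitive points of $\Sigma_\la$, and let $\chi$ be the nontrivial character modulo $4$. For odd $R$, a classical formula of Hurwitz (see \cite{Gro}) gives
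\begin{equation}\label{hurwitz}
r^*(R^2)=6R\prod_{\ell\mid R}\Bigl(1-\frac{\chi(\ell)}\ell\Bigr),\qquad r(R^2)=\sum_{g\mid R}r^*(g^2)\geq6\sum_{g\mid R}\varphi(g)=6R .
\end{equation}
For $z=(z_1,z_2)\in\Z[i]^2$, viewed as a column, put
\[
h(z)=\bigl(|z_1|^2-|z_2|^2,\ 2\operatorname{Re}z_1\bar z_2,\ 2\operatorname{Im}z_1\bar z_2\bigr)\in\Z^3 .
\]
Direct computation gives
\begin{equation}\label{hopf}
2zz^*=H(|z|^2,h(z)),\qquad z^*H(\alpha,\xi)z=\alpha|z|^2+\xi\cdot h(z).
\end{equation}
We recall the classical parametrization of Pythagorean quadruples.

\begin{lemma}\label{param}
Let $y\in\Z^3$ be primitive, with $|y|=R$ an odd integer. After a cyclic permutation of the coordinates, $y=h(z)$ for some $z\in\Z[i]^2$ with $|z|^2=R$.
\end{lemma}

\begin{proof}
Exactly one coordinate of $y$ is odd, and we may take it to be $y_1$. Then $\frac12H(R,y)$ is a Hermitian matrix over $\Z[i]$ of rank one and positive trace. Its column space is spanned by some $z\in\Z[i]^2$ with coprime entries, so the matrix equals $tzz^*$ for a positive rational $t$. The entries of $zz^*$ generate the unit ideal, so $t$ is an integer. By \eqref{hopf} we have $R=t|z|^2$ and $y=th(z)$, and primitivity gives $t=1$.
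\end{proof}

For $N\geq2$ define the theta function
\[
\Theta(\alpha,\xi)=\frac1N\sum_{z\in\Z[i]^2}e^{-\pi|z|^2/N}e\bigl(\alpha|z|^2+\xi\cdot h(z)\bigr)
\]
and the weight
\[
w(\alpha)=1+\sum_{1\leq b\leq N}\sum_{c=0}^{b-1}\frac{N}{b^2(1+N\|\alpha-c/b\|)^2}.
\]
The weight has period $1$, and $\int_0^1w\lesssim\log N$. The following estimate is the heart of the proof.

\begin{thm}\label{meanvalue}
For every $\eps>0$,
\[
\sup_{\xi\in\R^3}\int_0^1\frac{|\Theta(\alpha,\xi)|^2}{w(4\alpha)}\,d\alpha\lesssim_\eps N^\eps .
\]
\end{thm}

We prove it in Sections~\ref{large}--\ref{mean}. The lower bounds in Theorem~\ref{integer} are proved in Section~\ref{counter}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{integer}]
We have $C_1(\Sq,N)\leq N$ and $C_\infty(\Sq,N)=1$. By interpolation it is enough to treat $p=2$. Let $f\geq0$ be finitely supported. For $g\in\N$ and a cyclic permutation $\pi$ of the coordinates, put
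\[
B^{g,\pi}_Rf(x)=\frac1R\sum_{|z|^2=R}f(x-g\pi h(z)),
\]
and write $B_R$ when $g=1$ and $\pi$ is the identity. Sort the points of $\Sigma_{R^2}$ by the greatest common divisor $g$ of their coordinates. Lemma~\ref{param} and \eqref{hurwitz} give, for odd $R$,
\[
A_{R^2}f\leq\sum_\pi\sum_{g\mid R}\frac1g\,B^{g,\pi}_{R/g}f .
\]
On each coset of $g\Z^3$ the operators $B_R^{g,\pi}$ are copies of the $B_R$. The sum of $1/g$ costs a factor $\log N$, and so does a dyadic decomposition of the radii. It therefore suffices to show that
\begin{equation}\label{dyadic}
\Bigl\|\sup_{N/2\leq R\leq N}B_Rf\Bigr\|_{\ell^2}\lesssim N^\eps\|f\|_{\ell^2}.
\end{equation}

Let $T_\alpha$ be the convolution operator with multiplier $\Theta(\alpha,\cdot)$. By orthogonality,
\[
B_Rf=\frac NR\,e^{\pi R/N}\int_0^1e(-R\alpha)\,T_\alpha f\,d\alpha .
\]
The Cauchy--Schwarz inequality gives
\[
\sup_{N/2\leq R\leq N}|B_Rf(x)|^2\lesssim\log N\int_0^1\frac{|T_\alpha f(x)|^2}{w(4\alpha)}\,d\alpha .
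\]
Now sum over $x$. Plancherel's theorem and Theorem~\ref{meanvalue} yield \eqref{dyadic}.
\end{proof}

\section{Large values of the theta function}\label{large}

We need two facts from the geometry of numbers; see \cite{Cas,Henk}. Let $\Lambda\subset\R^k$ be a lattice, and let $\mathcal B$ be a symmetric convex body with successive minima $\nu_1\leq\dots\leq\nu_k$. Then, with constants depending only on $k$,
\begin{equation}\label{minkowski}
\nu_1\cdots\nu_k\asymp\frac{\operatorname{covol}\Lambda}{\operatorname{vol}\mathcal B},\qquad
\#(\Lambda\cap t\mathcal B)\lesssim\prod_{j=1}^k\Bigl(1+\frac t{\nu_j}\Bigr).
\end{equation}

For $L\geq1$ and $\xi\in\R^3$, let $\mathfrak M_L(\xi)$ be the set of $\alpha\in\R$ for which there are $q\in\N$, $a\in\Z$ and $m\in\Z^3$ with
\begin{equation}\label{triples}
a^2\equiv|m|^2\bmod q,\qquad q\leq\frac NL,\qquad|q\xi-m|\leq\frac1L,
\end{equation}
and
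\begin{equation}\label{arc}
\bigl|(q\alpha-a)^2-|q\xi-m|^2\bigr|\leq\frac q{NL}.
\end{equation}
This set has period $1$, and it is empty when $L>N$.

\begin{prop}\label{approx}
There is an absolute constant $C_0$ such that, for $L\geq1$, the inequality $|\Theta(\alpha,\xi)|\geq C_0L$ implies $4\alpha\in\mathfrak M_L(4\xi)$.
\end{prop}

The estimation of a quadratic exponential sum by the successive minima of a self-dual lattice goes back to Davenport \cite{Dav}; see also G\"otze \cite{Got}. Here the lattice is a module over $\Z[i]$, and this produces the congruence in \eqref{triples}.

\begin{proof}
Write $\theta=|\Theta(\alpha,\xi)|$ and $H=H(2\alpha,2\xi)$. The implied constants below are absolute, and $\theta\geq C_0$ is large in terms of them.

\emph{Step 1: a lattice.} Expand $\theta^2$ as a sum over pairs $(z+u,z)$. We have $|z+u|^2+|z|^2=2|z+u/2|^2+|u|^2/2$. By \eqref{hopf}, the part of the phase which depends on $z$ is $\operatorname{Re}(z^*Hu)$. Poisson summation in $z\in\Z[i]^2\cong\Z^4$ and the triangle inequality give
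\begin{equation}\label{weyl}
\theta^2\leq\frac14\sum_{v\in\Lambda}e^{-\pi|v|^2/2},\qquad
\Lambda=\Bigl\{\bigl(N^{-1/2}u,\ N^{1/2}(Hu-k)\bigr):u,k\in\Z[i]^2\Bigr\}\subset\C^4 .
\end{equation}
The lattice $\Lambda$ has covolume $1$ and is stable under multiplication by $i$. Its eight successive minima for the unit ball therefore occur in equal pairs, with values $\mu_1\leq\dots\leq\mu_4$. Choose $v_1,\dots,v_4\in\Lambda$, linearly independent over $\C$, with $|v_j|=\mu_j$.

Consider the nondegenerate skew-Hermitian form
\[
J\bigl((s,t),(s',t')\bigr)=s^*t'-t^*s'
\]
on $\C^2\times\C^2$. It satisfies $|J(v,v')|\leq|v||v'|$. Since $H$ is Hermitian, its value on the points of $\Lambda$ with parameters $(u,k)$ and $(u',k')$ is $k^*u'-u^*k'\in\Z[i]$. Consequently
\begin{equation}\label{vanish}
J(v,v')=0\qquad\text{whenever }v,v'\in\Lambda\text{ and }|v||v'|<1 .
\end{equation}
Subspaces of dimensions $j$ and $5-j$ cannot be $J$-orthogonal, so $\mu_1\mu_4\geq1$ and $\mu_2\mu_3\geq1$. In particular $\mu_3\geq1$. From \eqref{minkowski} and \eqref{weyl} we now obtain
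\begin{equation}\label{minima}
\mu_2\mu_3\lesssim1,\qquad\theta\lesssim(1+\mu_1^{-1})(1+\mu_2^{-1}).
\end{equation}

\emph{Step 2: an isotropic plane.} We claim that there are $v,v'\in\Lambda$, linearly independent over $\C$, such that $J$ vanishes on their span and $|v||v'|\lesssim1/\theta$. If $\mu_2<1$, then $v_1,v_2$ have these properties by \eqref{vanish} and \eqref{minima}.

Suppose that $\mu_2\geq1$. Then $\mu_3\lesssim1$ and $\mu_1\lesssim1/\theta$. By \eqref{vanish}, $v_1$ is orthogonal to $v_1,v_2,v_3$. These three vectors therefore span $v_1^\perp$ in the $\Q(i)$-vector space $V=\Q(i)\Lambda$.

The form $J$ vanishes on the plane $V_0=\{u=0\}$ in $V$. The space $V_0\cap v_1^\perp$ contains a vector which is not a multiple of $v_1$, since it equals $V_0$ if $v_1\in V_0$ and is nonzero in any case. Subtracting a multiple of $v_1$ from this vector, we find a nonzero isotropic vector in $\Q(i)v_2+\Q(i)v_3$.

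The matrix of $J$ on $v_2,v_3$ has bounded entries in $\Z[i]$, so it belongs to a fixed finite set. Hence there is a nonzero isotropic vector $v'\in\Z[i]v_2+\Z[i]v_3$ with bounded coefficients. Then $|v'|\lesssim1$, and the claim holds with $v=v_1$.

\emph{Step 3: a rational point.} Replace $v,v'$ by a $\Z[i]$-basis of $\Lambda\cap(\C v+\C v')$. This does not increase $|v\wedge v'|$, so $|v\wedge v'|\lesssim1/\theta$. Let $U$ and $M$ be the $2\times2$ matrices whose columns are, respectively, the parameters $u$ and $k$ of $v$ and $v'$. Put $d=\det U$. The six coordinates of $v\wedge v'$ give
\begin{equation}\label{plucker}
|d|\lesssim\frac N\theta,\qquad|(HU-M)\adj U|\lesssim\frac1\theta,\qquad|\det(HU-M)|\lesssim\frac1{N\theta},
\end{equation}
where the middle bound holds entrywise. Since $v,v'$ generate a direct summand of $\Lambda$, the numbers $d$ and $\det M$, together with the four entries of $M\adj U$, generate the unit ideal of $\Z[i]$.

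We have $d\neq0$. Otherwise the middle bound in \eqref{plucker} would force $M\adj U=0$. The identity
\[
\det(HU-M)=d\det H-\tr(\adj H\cdot M\adj U)+\det M
\]
and the last bound would then force $\det M=0$, so all six generators would vanish.

The vanishing of $J$ on $v,v'$ means that $M^*U=U^*M$. Hence $X=MU^{-1}$ is Hermitian. The fractional ideal $d^{-1}\Z[i]$ is generated by $1$, $\det X$ and the entries of $X$, so it is stable under complex conjugation. Thus $\bar d/d$ is a unit, and $d$ is a rational integer multiple of $1$, $i$ or $1\pm i$. It follows that $d$ divides some $q\in\N$ with $q\leq\sqrt2\,|d|$.

Now $qX$ is a Hermitian matrix over $\Z[i]$, and $q\det X\in\Z$. We may therefore write $2qX=H(a,m)$ with $a\in\Z$ and $m\in\Z^3$, and then
\[
a^2-|m|^2=4q\cdot q\det X\equiv0\bmod q .
\]
Finally,
\[
H(4q\alpha-a,\,4q\xi-m)=2q(H-X)=\frac{2q}d\,(HU-M)\adj U .
\]
By \eqref{plucker} this matrix has entries $O(1/\theta)$, and its determinant is
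\[
\frac{4q^2}d\det(HU-M)=O\Bigl(\frac q{N\theta}\Bigr).
\]
Also $q\lesssim N/\theta$. For $C_0$ large, these bounds give \eqref{triples} and \eqref{arc} at the point $(4\alpha,4\xi)$.
\end{proof}

\section{A sum over roots of quadratic congruences}\label{roots}

The next estimate counts the triples in \eqref{triples}. No Diophantine condition is imposed on $\xi$.

\begin{prop}\label{count}
Let $K\geq1$, $0<\Delta\leq1/4$ and $\xi\in\R^3$. Then
\[
\sum_{1\leq q\leq K}\ \sum_{\substack{m\in\Z^3\\|q\xi-m|\leq\Delta}}\ \sum_{\substack{a\bmod q\\a^2\equiv|m|^2\bmod q}}\min\Bigl(\frac1{K\Delta},\frac1{(a,q)^2}\Bigr)\lesssim_\eps K^\eps .
\]
\end{prop}

\begin{proof}
For each pair $q,m$ in the sum, write $\gcd(q,|m|^2)=g^2t$ with $t$ squarefree. Every root $a$ satisfies $g^2t\mid a^2$, so $gt$ divides $(a,q)$.

There are at most $2\tau(q)g$ roots. To see this, work modulo a prime power $\ell^k$, and let $\ell^s=\gcd(\ell^k,|m|^2)$. If $s=k$, there are $\ell^{\lfloor k/2\rfloor}$ roots. If $s<k$, there are none unless $s$ is even, and then there are at most $2\ell^{s/2}$, or twice as many when $\ell=2$. Hence the sum over $a$ is
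\begin{equation}\label{inner}
\lesssim K^\eps\min\Bigl(\frac g{K\Delta},\frac1{gt^2}\Bigr).
\end{equation}

Fix $g$, and let $P_g\subset g^2\Z\times\Z^3$ be the set of vectors $(q,m)$ in the sum with this value of $g$. It suffices to show that $P_g$ contributes $O(K^\eps/g)$, since $g\leq\sqrt K$.

Suppose first that $P_g$ contains linearly independent vectors $(q,m)$ and $(q',m')$. Then $qm_j'\neq q'm_j$ for some $j$. Because $\Delta<1/2$, the number $q$ determines $m$, and so the projection $(q,m)\mapsto(q,m_j)$ is injective on $P_g$. Its image lies in the lattice $g^2\Z\times\Z$ and in the parallelogram
\[
\{(x,y)\in\R^2:|x|\leq K,\ |x\xi_j-y|\leq\Delta\}.
\]
This parallelogram contains two independent lattice points, so both of its successive minima are at most $1$. By \eqref{minkowski}, $\#P_g\lesssim K\Delta/g^2$. The first bound in \eqref{inner} gives the required estimate.

In the remaining case, all elements of $P_g$ are positive integer multiples $j(q_0,m_0)$ of one primitive vector. Here $j$ divides both $q$ and $|m|^2$, so $j\mid g^2t$. Each value of $t$ therefore occurs for at most $\tau(g^2t)\lesssim K^\eps$ elements of $P_g$. Summing the second bound in \eqref{inner} over $t$ completes the proof.
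\end{proof}

\section{Proof of Theorem~\ref{meanvalue}}\label{mean}

Since $w\geq1$, the set where $|\Theta|<4C_0$ contributes $O(1)$. Split the rest into the sets where $C_0L\leq|\Theta|<2C_0L$, with $L\geq4$ a power of two. By Proposition~\ref{approx}, only $O(\log N)$ values of $L$ occur. After the substitution $(4\alpha,4\xi)\mapsto(\alpha,\xi)$, it suffices to prove that
\begin{equation}\label{goal}
L^2\int_{\mathfrak M_L(\xi)\cap[0,1]}\frac{d\alpha}{w(\alpha)}\lesssim N^\eps
\end{equation}
uniformly in $L$ and $\xi$.

Fix $q,m,a$ satisfying \eqref{triples}. Let $I$ be the set of $\alpha$ satisfying \eqref{arc}, and put
\[
D=D(q,m)=\max\Bigl(|q\xi-m|,\ \sqrt{q/(NL)}\Bigr).
\]
From \eqref{triples} we have $q/N\leq D\leq1/L$. Solving the inequality \eqref{arc} for $q\alpha-a$ shows that
\[
|I|\lesssim\frac1{NLD},\qquad\text{and}\qquad|q\alpha-a|\leq2D\quad\text{for }\alpha\in I .
\]
In the definition of $w$, keep only the term for which $c/b\equiv a/q\bmod1$ and $b=q/(a,q)$. Since $ND/q\geq1$, this gives
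\[
w(\alpha)\geq\frac{N(a,q)^2}{q^2(1+2ND/q)^2}\geq\frac{(a,q)^2}{9ND^2}\qquad(\alpha\in I).
\]
Combining this with $w\geq1$, we obtain
\[
L^2\int_I\frac{d\alpha}{w(\alpha)}\lesssim\min\Bigl(\frac L{ND},\frac{LD}{(a,q)^2}\Bigr)\leq\min\Bigl(\frac1{qD},\frac1{(a,q)^2}\Bigr).
\]
By periodicity we need only sum this over $q$, $m$ and $a\bmod q$. Group the terms according to $K/2<q\leq K$ and $\Delta/2<D\leq\Delta$, where $K$ and $\Delta$ are powers of two. Since $1/N\leq D\leq1/4$, there are $O(\log^2N)$ groups, and Proposition~\ref{count} bounds each of them by $O(N^\eps)$. This proves \eqref{goal}, and with it Theorem~\ref{meanvalue}. \qed

\section{The maximal function over all admissible radii}

Theorem~\ref{all} rests on two known facts. The first is a consequence of the divisor bound; see \cite[Lemma~3.1]{Mud}.

\begin{lemma}\label{circle}
Fix $c>0$. A plane given by an equation with integer coefficients of size $O(\la^c)$ contains $O_{c,\eps}(\la^\eps)$ points of $\Sigma_\la$.
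\end{lemma}

The second is a case of the incidence theorem of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}. The dependence on $t$ is recorded in \cite[Theorem~B.1]{BM} and \cite[Lemma~3.2]{Mud}.

\begin{lemma}\label{incidence}
Consider $P$ points and $V$ hyperplanes in $\R^4$, such that any two of the points lie together on fewer than $t$ of the hyperplanes. The number of incidences is $O_\eps\bigl(t\,(P^{6/7+\eps}V^{4/7}+P+V)\bigr)$.
\end{lemma}

These tools were combined in \cite{BM,Mud} to study additive energy on lattice spheres, and Han and Yang \cite{HY} used incidence bounds for averages of fixed radius in higher dimensions. We let the radius vary by treating each sphere as a point of $\R^4$.

\begin{proof}[Proof of Theorem~\ref{all}]
Testing on a point mass and using \eqref{siegel}, we get
\[
C_p(\Gamma,N)^p\geq\sum_{\la\in\Gamma,\ \la\leq N^2}r(\la)^{1-p}\gtrsim N^{3-p-\eps}.
\]

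For the upper bound it is enough to treat the maximal operator $\mathcal M$ over $\Gamma\cap[N^2/4,N^2]$. We show that for finite sets $E$ and $s>0$,
\begin{equation}\label{rwt}
\#\{\mathcal M\1_E>s\}\lesssim N^{1/2+\eps}s^{-5/2}\,\#E .
\end{equation}
This says that $\mathcal M$ has restricted weak type norm $O(N^{3/p-1+\eps})$ at $p=5/2$. Its norms on $\ell^1$ and $\ell^\infty$ are at most $N^2$ and $1$, so the theorem then follows by interpolation.

Partition $\Z^3$ into cubes of side $N$. Let $F$ be the part of $\{\mathcal M\1_E>s\}$ in one cube, and let $E'$ be the part of $E$ within distance $N$ of that cube. Put $P=\#F\lesssim N^3$ and $V=\#E'$. We may assume that $F$ is nonempty.

For each $x\in F$ choose $\la(x)\in\Gamma\cap[N^2/4,N^2]$ with $A_{\la(x)}\1_E(x)>s$. Let $k$ be the least number of points of $E'$ on any of the spheres $x+\Sigma_{\la(x)}$. By \eqref{siegel},
\[
sN^{1-\eps}\lesssim k\lesssim N^{1+\eps}.
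\]
Associate to $x\in F$ the point $(x,\la(x)-|x|^2)\in\R^4$, and to $y\in E'$ the hyperplane
\[
\{(x,u)\in\R^3\times\R:u=|y|^2-2x\cdot y\}.
\]
They are incident exactly when $|x-y|^2=\la(x)$. Two of our spheres which meet do so inside a plane with integer coefficients $O(N^2)$. By Lemma~\ref{circle} we may take $t\lesssim N^\eps$ in Lemma~\ref{incidence}, and so
\[
kP\lesssim N^\eps\bigl(P^{6/7}V^{4/7}+P+V\bigr).
\]
We claim that $k^{5/2}P\lesssim N^{3+\eps}V$. If the first term dominates, then $k^{7/4}P^{1/4}\lesssim N^\eps V$, and we multiply by $(kP)^{3/4}\lesssim N^{3+\eps}$. If the second dominates, then $k\lesssim N^\eps$, and we use $P\lesssim N^3\leq N^3V$. If the third dominates, we multiply by $k^{3/2}\lesssim N^{3/2+\eps}$.

Hence $P\lesssim N^{1/2+\eps}s^{-5/2}V$. The sets $E'$ have bounded overlap, so summing over the cubes gives \eqref{rwt}.
\end{proof}

\section{Counterexamples}\label{counter}

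The obstruction is easiest to see for a sphere resting on the plane $y_3=0$. The height of each of its primitive points is a sum of two squares, and such numbers have density zero.

\begin{proof}[Proof of the lower bounds in Theorem~\ref{integer}]
Put $\kappa(R)=\sum_{g\mid R}1/\varphi(g)$. For odd $R$ and $g\mid R$, formula \eqref{hurwitz} gives $r^*(R^2/g^2)\leq r^*(R^2)/\varphi(g)$. Hence
\[
r(R^2)\leq\kappa(R)\,r^*(R^2),\qquad r^*(R^2)\leq6R\,\kappa(R).
\]
Since $\sum_{R\leq N}\kappa(R)\lesssim N$, there is a set $\mathcal R$ of $\gtrsim N$ odd integers $R\leq N$ for which $r(R^2)\lesssim r^*(R^2)\lesssim R$. Testing on a point mass gives
\[
C_p(\Sq,N)^p\geq\sum_{R\in\mathcal R}r(R^2)^{1-p}\gtrsim N^{2-p}.
\]

Next let $u\in\Sigma_{R^2}$ be primitive, so that $(R+u_3)(R-u_3)=u_1^2+u_2^2$. Suppose that $R+u_3\neq0$, and let $\ell\equiv3\bmod4$ be a prime dividing it. Then $\ell$ divides $u_1$ and $u_2$. By primitivity $\ell\nmid u_3$, and hence $\ell\nmid R-u_3$. Thus $\ell$ has the same exponent in $R+u_3$ as in $u_1^2+u_2^2$, and this exponent is even. So $R+u_3$ is a sum of two squares, as it also is when it vanishes.

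Let $E$ be the set of $y\in\Z^3\cap[-2N,2N]^3$ for which $y_3$ is a sum of two squares. By Landau's theorem, $\#E\lesssim N^3/\sqrt{\log N}$. If $|x_1|,|x_2|\leq N$ and $x_3=R\in\mathcal R$, then
\[
A_{R^2}\1_E(x)\geq\frac{r^*(R^2)}{r(R^2)}\gtrsim1 .
\]
There are $\gtrsim N^3$ such points $x$, so $C_p(\Sq,N)^p\gtrsim\sqrt{\log N}$.
\end{proof}

For Theorem~\ref{nikodym} we impose the tangency only modulo $\ell^2$, but for many primes $\ell$ at once. The device of testing on a periodic set, with a radius chosen for each residue class of centres, is Zienkiewicz's; see \cite{CH}. In that example a sublattice captures a small part of each sphere. Here each sphere avoids the complement of the test set altogether.

Let $B$ be the symmetric bilinear form with $B(y,y)=Q(y)$, and let $\ell$ be an odd prime modulo which $Q$ is nondegenerate. Nondegenerate forms over $\mathbb F_\ell$ are classified by dimension and discriminant, so $Q\bmod\ell$ is the orthogonal sum of a line and an anisotropic plane. Choose $v\in\Z^3$ whose reduction spans that line, and put
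\[
c_\ell=Q(v),\qquad\phi_\ell(y)=B(v,y)/c_\ell,\qquad Q_\ell(y)=Q\bigl(y-\phi_\ell(y)v\bigr).
\]
We regard these quantities modulo $\ell^2$. Then $c_\ell$ is a unit, the homomorphism $\phi_\ell:\Z^3\to\Z/\ell^2\Z$ is surjective, and
\[
Q(y)\equiv c_\ell\,\phi_\ell(y)^2+Q_\ell(y)\bmod\ell^2 .
\]
By anisotropy, $\ell\mid Q_\ell(y)$ implies $\ell^2\mid Q_\ell(y)$.

Say that $\la$ is \emph{adapted to $x$ at $\ell$} if one of the following holds:
\begin{enumerate}
\item[(a)] $\ell\nmid\phi_\ell(x)$ and $\la\equiv c_\ell\,\phi_\ell(x)^2\bmod\ell^2$;
\item[(b)] $\ell\mid\phi_\ell(x)$ and $\ell\parallel\la$.
\end{enumerate}

\begin{lemma}\label{avoid}
If $\la$ is adapted to $x$ at $\ell$, then no $y\in\Z^3$ with $Q(x-y)=\la$ has $\ell\parallel\phi_\ell(y)$.
\end{lemma}

\begin{proof}
For such a $y$ we would have
\[
Q_\ell(x-y)\equiv\la-c_\ell\,\phi_\ell(x)^2+2c_\ell\,\phi_\ell(x)\phi_\ell(y)\bmod\ell^2 .
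\]
The right side is congruent to $2c_\ell\,\phi_\ell(x)\phi_\ell(y)$ in case (a), and to $\la$ in case (b). Either way $\ell\parallel Q_\ell(x-y)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nikodym}]
Write $\delta=\delta(\LL)$, and fix $k\in\N$ with $(1-\delta/2)^k<\eps$. Since the sum of the reciprocals of the primes diverges, there is a finite set $\PP$ of primes as above with
\[
\sum_{\ell\in\PP}\frac1{\ell^2}\leq\frac\delta4,\qquad
\eta:=\prod_{\ell\in\PP}\Bigl(1-\frac{\ell-1}{2\ell^2}\Bigr)<\frac{\eps\delta}{4k}.
\]
Put $q=\prod_{\ell\in\PP}\ell^2$. For $\PP'\subseteq\PP$ define two sets of period $q$:
\begin{align*}
E(\PP')&=\{y:\text{no }\ell\in\PP'\text{ has }\ell\parallel\phi_\ell(y)\},\\
F(\PP')&=\{x:\text{some }t\in\LL_q\text{ is adapted to }x\text{ at every }\ell\in\PP'\}.
\end{align*}
By Lemma~\ref{avoid}, this pair of sets has the containment property in the theorem. It remains to arrange the densities.

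Choose $\PP'\subseteq\PP$ and $x\in(\Z/q\Z)^3$ uniformly and independently. Then the expectation of $\dens E(\PP')$ is $\eta$. Fix a quadratic nonresidue $n_\ell$ for each $\ell\in\PP$, and define a random class $t\bmod q$ as follows.
\begin{itemize}
\item If $\ell\nmid\phi_\ell(x)$ and $\ell\in\PP'$, take $t\equiv c_\ell\,\phi_\ell(x)^2\bmod\ell^2$.
\item If $\ell\nmid\phi_\ell(x)$ and $\ell\notin\PP'$, take $t\equiv n_\ell c_\ell\,\phi_\ell(x)^2\bmod\ell^2$.
\item If $\ell\mid\phi_\ell(x)$, choose $t\bmod\ell^2$ uniformly among the classes with $\ell\parallel t$, independently of all other choices.
\end{itemize}
By construction, $t$ is adapted to $x$ at every $\ell\in\PP'$. The components $t\bmod\ell^2$ are independent, by the Chinese remainder theorem. Each unit modulo $\ell^2$ occurs with probability $\frac12\cdot\frac2{\ell^2}=\ell^{-2}$, and each class with $\ell\parallel t$ occurs with probability $\frac1{\ell(\ell-1)}\geq\ell^{-2}$. Hence every class modulo $q$ which is not divisible by $\ell^2$ for any $\ell\in\PP$ has probability at least $1/q$. It follows that
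\[
\mathbb E\dens F(\PP')\geq\mathbb P(t\in\LL_q)\geq\delta-\sum_{\ell\in\PP}\ell^{-2}\geq\frac{3\delta}4 .
\]
By Markov's inequality, $\dens E(\PP')>4\eta/\delta$ with probability at most $\delta/4$. So some $\PP'$ satisfies
\[
\dens E(\PP')\leq\frac{4\eta}\delta<\frac\eps k,\qquad\dens F(\PP')\geq\frac\delta2 .
\]

Finally, choose $x_1,\dots,x_k\in(\Z/q\Z)^3$ uniformly and independently, and put
\[
E=\bigcup_{j=1}^k\bigl(x_j+E(\PP')\bigr),\qquad F=\bigcup_{j=1}^k\bigl(x_j+F(\PP')\bigr).
\]
The containment property persists, and $\dens E<\eps$. The expected density of the complement of $F$ is at most $(1-\delta/2)^k<\eps$, so a suitable choice of the $x_j$ exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{failure}]
(1) Take $E$ and $F$ from Theorem~\ref{nikodym}. By periodicity, finitely many $\la$ suffice to serve all $x\in F$. For large $K$, the maximal function of the indicator of $E\cap[-2K,2K]^3$ therefore equals $1$ on $F\cap[-K,K]^3$. As $K\to\infty$, the size of the second set divided by that of the first has a limit of at least $(1-\eps)/(8\eps)$. Since $\eps$ is arbitrary, no restricted weak type inequality holds.

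(2) For $j\geq1$ apply Theorem~\ref{nikodym} with $2^{-j}\eps$ in place of $\eps$, obtaining $E_j$ and $F_j$. Select finitely many $\la\geq j$ in $\LL$ which serve all $x\in F_j$. Let $C$ be a cube whose side is a large multiple of the common period. By the Rokhlin lemma for $\Z^3$ \cite{Con}, there is a set $Z\subseteq\Omega$ whose translates $T^xZ$, $x\in C$, are disjoint and have total measure greater than $1-2^{-j}$. Put
\[
G_j=\bigcup_{x\in E_j\cap C}T^xZ,\qquad\text{so that}\quad\mu(G_j)<2^{-j}\eps .
\]
Suppose that $\omega\in T^xZ$ with $x\in F_j$, and that $x+\operatorname{supp}\sigma_\la\subseteq C$ for all the selected $\la$. Then one of the selected averages of $\1_{G_j}$ equals $1$ at $\omega$. If $C$ is large enough, this covers all $\omega$ outside a set of measure $3\cdot2^{-j}$.

By the Borel--Cantelli lemma, $G=\bigcup_jG_j$ has the first stated property. Where the averages of $\1_G$ converge, their limit is therefore $1$ almost everywhere. By Fatou's lemma, the set of convergence has measure at most $\mu(G)<\eps$.
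\end{proof}

\begin{proof}[Proof of Corollary~\ref{pinned}]
For each $q\in\N$ the set $q^2\Gamma$ has positive density. Apply Theorem~\ref{nikodym} to it, with $Q(y)=|y|^2$ and $2^{-q-1}\eps$ in place of $\eps$, obtaining $E_q$ and $F_q$. Translate each set $F_q\setminus E_q$ by an independent random vector, uniform modulo its period, and let $G$ be the intersection of the translates. Then $G$ omits the required distances. Each point of $\Z^3$ lies in $G$ with probability at least $1-\eps$. By Fatou's lemma the expected upper density of $G$ is at least $1-\eps$, so some choice of the translates gives the corollary.
\end{proof}

\end{document}
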